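\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Ot}{\tilde O}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\mc}{\operatorname{mc}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\title{Expander Hierarchies and Tree Flow Sparsifiers\\ in Polylogarithmic Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goranci, R\"acke, Saranurak and Tan maintain an expander hierarchy of a fully dynamic unweighted graph in $2^{O(\log^{3/4}n)}$ amortized update time, and obtain from it a tree flow sparsifier of quality $2^{O(\log^{3/4}n)}$. We reduce the update time to polylogarithmic. Against an adaptive adversary, we explicitly maintain:
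\begin{enumerate}
\item a $(1/\polylog(n),\phi)$-expander hierarchy with no slack in $\Ot(1/\phi^2)$ amortized time, for every $1/n\le\phi\le1/\polylog(n)$;
\item a single tree flow sparsifier of quality $(\log n)^{O(\log\log n)}$ in $\polylog(n)$ amortized time.
\end{enumerate}
The first result rests on one potential function for the whole hierarchy, which keeps recourse from multiplying across levels. The second stacks $O(\log\log n)$ hierarchies at doubly exponentially growing capacity scales. Polylogarithmic quality in polylogarithmic time remains open.
\end{abstract}

\section{Introduction}

Many cut and flow problems are easy on trees. A \emph{tree flow sparsifier} of quality $q$ for a graph $G$ is a capacitated tree containing the vertices of $G$ such that every demand routable in $G$ is routable in the tree, and every demand routable in the tree is routable in $G$ with congestion $q$. (If $G$ is disconnected, it is a forest.) R\"acke~\cite{Rac02} proved that polylogarithmic quality is always possible, and such trees can be built in near-linear time~\cite{RST14,Pen16}.

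Goranci, R\"acke, Saranurak and Tan~\cite{GRST21} gave the first fully dynamic construction. They introduced the \emph{expander hierarchy}, which repeatedly decomposes a graph into expanders and contracts them. Later work simplified its maintenance~\cite{HKPW23} and extended it to capacitated graphs~\cite{BCK24}, but the bounds stayed superpolylogarithmic for two reasons. An update at one level causes several updates at the next, and these factors multiply. Every level also loses a factor in quality, and these multiply too. We remove the first product and shorten the second to $O(\log\log n)$ factors.

\subsection{Our Results: Polylogarithmic Update Time}

We use the definitions of~\cite{GRST21}. The volume of a vertex set is the sum of its degrees. A graph is a \emph{$\phi$-expander} if every set $S$ with at most half the total volume is left by at least $\phi\vol(S)$ edges. Let $\out(U)$ be the number of edges leaving $U$. The graph $G[U]^w$ is the induced subgraph $G[U]$ with every such edge replaced by $\lceil w\rceil$ self-loops at its endpoint in $U$. A partition of the vertices is an \emph{$(\alpha,\phi)$-decomposition with slack $s$} if its parts $U$ have numbers $\phi_U\ge\phi$ such that
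\begin{enumerate}
\item $\sum_U\out(U)\le\Ot(\phi\vol(G))$;
\item every $G[U]^{\alpha/\phi_U}$ is a $(\phi_U/s)$-expander;
\item every part has $\out(U)\le\Ot(\phi_U\vol_G(U))$.
\end{enumerate}
Let $G^0=G$, and obtain $G^{i+1}$ by contracting the parts of such a decomposition of $G^i$, until no edge remains. The tree that records the contractions is an \emph{$(\alpha,\phi)$-expander hierarchy}. The main theorem of~\cite{GRST21} maintains it for $\alpha=1/\polylog(n)$ and $\phi=2^{-\Theta(\log^{3/4}n)}$, with slack $2^{O(\sqrt{\log n})}$, in $2^{O(\log^{3/4}n)}$ amortized time.

\begin{theorem}\label{thm:main}
There are $\alpha=1/\polylog(n)$ and $\eta=\polylog(n)$ such that the following holds for every $1/n\le\phi\le1/(2\eta)$. An $(\alpha,\phi)$-expander hierarchy with slack $1$ and depth $O(1+\log n/\log\frac1{\eta\phi})$ of a fully dynamic unweighted $n$-vertex graph can be maintained explicitly in $\Ot(1/\phi^2)$ amortized update time. All contracted graphs together undergo $\Ot(1)$ amortized edge changes per update. The algorithm succeeds with high probability against an adaptive adversary.
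\end{theorem}

For $\phi=1/\eta^2$ the update time is polylogarithmic and the depth is $O(\log n/\log\log n)$. In general, the whole hierarchy now costs as much as pruning one expander~\cite{SW19}, up to polylogarithmic factors.

A hierarchy of depth $t$ is a tree flow sparsifier of quality $(\log n)^{O(t)}/\phi$~\cite[Section~5]{GRST21}. This bound is at best $2^{O(\sqrt{\log n\log\log n})}$, even in the static setting. Combining several hierarchies gives a much better tree.

\begin{theorem}\label{thm:tree}
A tree flow sparsifier of quality $(\log n)^{O(\log\log n)}$ of a fully dynamic unweighted $n$-vertex graph can be maintained explicitly in $\polylog(n)$ amortized update time. The algorithm succeeds with high probability against an adaptive adversary.
\end{theorem}

The ideal statement would have polylogarithmic quality, and we do not reach it. Both algorithms are also randomized and amortized, so they do not replace the deterministic worst-case variant of~\cite{GRST21}.

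\subsection{Applications}

Table~\ref{tab} compares Theorem~\ref{thm:tree} with earlier dynamic cut structures. The $j$-tree structures have better quality and allow capacities. However, they need polynomial update time and preserve each fixed cut with high probability, whereas our tree preserves all cuts and flows at once.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Structure & Quality & Update time\\ \hline
\cite{GRST21} & one tree & $2^{O(\log^{3/4}n)}$ & $2^{O(\log^{3/4}n)}$\\
\cite{BCK24} & one tree, capacities & $2^{O(\log^{3/4}n\log\log n)}$ & $2^{O(\log^{3/4}n\log\log n)}$\\
\cite{CGH20} & $j$-trees, capacities & $\polylog(n)$ & $\Ot(n^{2/3})$\\
\cite{GHK26} & $j$-trees, capacities & $\polylog(n)$ & $\Ot(n^{\epsilon})$\\
Theorem~\ref{thm:tree} & one tree & $(\log n)^{O(\log\log n)}$ & $\polylog(n)$\\ \hline
\end{tabular}
\caption{Randomized fully dynamic structures, with amortized update times.}\label{tab}
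\end{table}

\begin{corollary}\label{cor:app}
With $\polylog(n)$ amortized update time against an adaptive adversary, one can return for any terminal set $C$, in $\Ot(|C|)$ time, a forest with $O(|C|)$ edges that is a flow sparsifier of quality $(\log n)^{O(\log\log n)}$ for demands on $C$.
\end{corollary}

As in~\cite{GRST21}, queries about flows and cuts among the terminals can then be answered on this forest.

\subsection{Comparison of Techniques}

Our potential resembles the charging scheme for the static decomposition in~\cite{GRST21} and Dasgupta's cost function~\cite{Das16}. Korhonen~\cite{Kor25} maintains well-linked decompositions of bounded-treewidth graphs with a potential of a similar kind. Maintaining a decomposition by sparse cuts alone, with an embedded witness, is due to Hua, Kyng, Probst Gutenberg and Wu~\cite{HKPW23}; their overhead is $n^{o(1)}$ and ours must be polylogarithmic. Witnesses with unembedded edges appear in~\cite{CGL20}. Preserving small cuts by small gadgets is the idea of connectivity mimicking networks~\cite{CDK21,Liu20,JS21}, and our gadgets come from the theorem of Kratsch and Wahlstr\"om~\cite{KW20}. Sparsifying against an adaptive adversary through edge-disjoint expanders is due to Bernstein et al.~\cite{BBG22}.

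\section{Technical Overview}

\subsection{One Potential for All Levels}

We treat the hierarchy as the state of a local search. A cluster with a sparse cut is split. If too many edges survive a level, everything above that level is merged into one cluster. Both moves decrease one potential, in which each edge pays $O(1)$ per level, so an update raises the potential by only $O(\log n)$.

A split may disturb the next level badly. The resulting splits, however, decrease the same potential and pay for themselves. For this argument we must cut only along cuts that really are sparse, which ordinary expander pruning does not guarantee.

\subsection{Doubly Exponential Capacity Scales}

Fix a threshold $N$. With $N^{O(1)}$ time per update we can check, in the original graph, that clusters with $O(N)$ boundary edges are well linked. If a check fails, cutting along the violating cut again decreases the potential. Contracting all these clusters therefore loses one polylogarithmic factor, however deeply they are nested. What remains is highly connected, and we replace it by a graph whose edges have capacity $\sqrt N$ and which is updated about $\sqrt N$ times less often.

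The lower update rate pays for a polynomially larger threshold in the next round, so $O(\log\log n)$ rounds suffice. To form the new edges we must move endpoints of old edges together, which requires spare capacity. We borrow it from the output of the \emph{next} round and show that this feedback is a contraction.

\section{Preliminaries}

\paragraph{General Notation.}
Graphs are undirected and may have parallel edges. A self-loop adds one to the degree. The input starts without edges, undergoes $\poly(n)$ updates, and never has more than $m$ edges, where $n\le m\le\poly(n)$. Isolated vertices need not be stored. Let $\ell=\lceil\log_2 4m\rceil$. The notations $\Ot(\cdot)$ and $\polylog$ refer to $m$ and have absolute exponents.

We write $\delta_H(S)$ for the capacity of the cut $S$ in $H$, and we describe cuts by \emph{placing} vertices on two sides. If $V(G)\subseteq V(H)$, let $\mc_H(S)=\min\{\delta_H(S'):S'\cap V(G)=S\}$. We call $H$ \emph{$\beta$-equivalent} to $G$ if $\delta_G(S)/\beta\le\mc_H(S)\le\beta\delta_G(S)$ for all $S$.

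\paragraph{Known Results.}
Randomness enters only through the next three facts. Each use draws fresh bits and computes a static object that is correct with probability $1-m^{-c}$, for any desired constant $c$. We condition on all uses being correct. The remaining arguments hold for every update sequence, and hence against an adaptive adversary.

\begin{fact}[Cut-matching game~\cite{KRV09}]\label{f:krv}
Let $M\le\poly(m)$ be even. In each of $r=O(\ell^2)$ rounds, the cut player names a bisection of $M$ elements in $\Ot(M)$ time and receives an arbitrary perfect matching across it. In the union of the matchings, every set $A$ with $|A|\le M/2$ is left by at least $|A|/2$ edges.
\end{fact}

\begin{fact}[Decomposition and pruning~\cite{SW19}]\label{f:sw}
Let a graph have positive integer weights $w(v)\ge\deg(v)$ of total $W$, and let $\epsilon\ge1/\polylog$. In $\Ot(W)$ time we can partition the vertices so that at most $\epsilon W$ edges run between parts and every cut inside a part has value at least $1/\polylog$ times the weight of its lighter side.

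Call the deletion of an edge from a part a \emph{hit}; the caller may declare further hits. The cut property can be maintained by pruning vertices and eventually discarding the part. Until a part is discarded, its pruned weight plus its number of hits is at most a tenth of its original weight. The time, and the weight pruned or discarded, are $\Ot(1)$ amortized per hit.
\end{fact}

To obtain this form from~\cite{SW19}, add $w(v)$ self-loops at every $v$, decompose into $\phi_0$-expanders with $\phi_0=\epsilon/\polylog$, and discard a part $X$ after $\phi_0w(X)/100$ hits.

\begin{fact}[Cut covering~\cite{KW20}]\label{f:kw}
Given a graph and a vertex set $X$, we can find in polynomial time a set of $O(|X|^3)$ vertices that contains a minimum $(A,A')$-vertex cut for all $A,A'\subseteq X$. The cuts may contain vertices of $X$.
\end{fact}

We also use the polynomial-time $O(\ell)$-approximation for sparsest cut with vertex weights~\cite{LR99}, the $O(\log n)$ flow-cut gap~\cite{LLR95,AR98}, Euler tour trees~\cite{HK99}, and deterministic dynamic minimum spanning forests with $\Ot(1)$ amortized update time~\cite{HLT01}.

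\paragraph{Two Routines.}
The first is a local version of Dinitz's algorithm, as in~\cite{OZ14}. The second is the logarithmic method~\cite{BS80}.

\begin{lemma}[Local flow]\label{l:flow}
Let $p$ tokens lie on the vertices of an unweighted graph with integer sink capacities. Suppose every set of total sink capacity at most $p$ has volume at most $\nu$, where $\nu\ge p$. For an integer $C\ge1$, in $\Ot(\nu C)$ time we can route some tokens to sinks with congestion at most $C$, and find a set $S$ that contains all unrouted tokens, has no unused sink capacity, and has $\delta(S)\le3\nu/C$.
\end{lemma}
\begin{proof}
Give every edge capacity $C$. Add blocking flows while some unrouted token has residual distance at most $C$ to an unused sink. There are at most $C+1$ phases. Each scans only vertices with full sinks, which have volume at most $\nu$, and each augmentation takes $O(C)$ time.

At the end, the breadth-first layers $0,\dots,C$ around the unrouted tokens are full. For some $j<C$, at most $\nu/C$ edges join layers $j$ and $j+1$. Let $S$ be the union of layers $0,\dots,j$. Every other edge leaving $S$ carries $C$ units outwards, and the net outflow is at most $p$. So there are at most $(p+\nu)/C$ such edges.
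\end{proof}

Several of our structures keep a changing set of at most $\poly(m)$ \emph{jobs} served. A job is \emph{pending} when it arrives. It may later be deleted, or be \emph{cancelled}, which counts as a new arrival. A \emph{step} takes all $p$ pending jobs. It either serves at least $p/f$ of them, which form a \emph{layer}, or \emph{fails}, in which case all $p$ count as new arrivals. \emph{Dissolving} a layer makes its jobs pending and does not count as an arrival.

\begin{lemma}[Layers]\label{l:layers}
Steps can be scheduled so that at most $L=O(f\ell^2)$ layers exist at any time, layers are dissolved newest first, and the sum of $p$ over all steps is $O(f\ell)$ times the number of arrivals.
\end{lemma}
\begin{proof}
Keep bins $0,1,\dots,O(\ell)$. When jobs are pending, take the least $j$ such that they and the jobs in bins $0,\dots,j$ number at most $2^j$. Dissolve these bins, run steps until no job is pending or a step fails, and put the new layers in bin $j$. This creates $O(f\ell)$ layers, and the values of $p$ sum to $O(f2^j)$. At least $2^{j-1}$ of the jobs were pending or in lower bins, and we charge them. Each job is charged $O(\ell)$ times per arrival. Lower bins always hold newer layers.
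\end{proof}

\section{Maintaining Expansion by Sparse Cuts}

This section provides the structure that watches a single cluster.

\begin{lemma}\label{l:cert}
There is $\gamma=\polylog$ such that the following holds for $1/m\le\varphi\le1/\gamma$. Let $X$ be an initially empty dynamic graph with self-loops and volume at most $\poly(m)$. A data structure answers each query in one of two ways:
\begin{enumerate}
\item it correctly declares that $X$, without its isolated vertices, is a $\varphi$-expander; or
\item it returns a set $S$ with $0<\vol(S)\le\vol(X)/2$ and $\delta_X(S)\le\gamma\varphi\vol(S)$, and removes $S$ from $X$.
\end{enumerate}
Assign cost $1/\varphi$ to deleting an edge, $\vol(S)$ to a returned set, and $1$ to any other update or query. The total time is $\Ot(1/\varphi)$ times the total cost.
\end{lemma}
\begin{proof}
Put two \emph{units} at every edge end and every self-loop, so that there are $M=2\vol(X)$ units. Take $r$ from Fact~\ref{f:krv} and $L$ from Lemma~\ref{l:layers} with $f=2$. Set
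\[
D=10rL,\qquad C=\lfloor1/(5r\varphi)\rfloor\ge1/(10r\varphi),\qquad\gamma=480r^2D.
\]

\emph{Building a witness.} Play the cut-matching game on the units. In each round, apply Lemma~\ref{l:flow} with $\nu=M$ to route one half to the other. If more than $M/(8rD)$ tokens stay unrouted, both sides of the resulting cut hold more than $M/(8rD)$ units. Its smaller side $S$ then has $\delta_X(S)\le3M/C\le\gamma\varphi\vol(S)$, and we abandon the game and return $S$. Otherwise we complete the matching arbitrarily and call the added pairs \emph{broken}.

The union of the matchings is the \emph{witness}. A witness edge also breaks when its path loses an edge or an end unit. A current unit is \emph{sound} if it took part in the game and has no broken edge, and \emph{needy} otherwise. Just after a build, at most $M/(4D)$ units are needy.

\emph{Queries.} Build a new witness if there is none or if more than $M/(2D)$ units are needy. Each needy unit has $D$ jobs, managed by Lemma~\ref{l:layers}, so there are at most $M/2$ jobs. A step applies Lemma~\ref{l:flow} to the $p$ pending jobs, with every unit a sink of capacity one and $\nu=p$. If at least half are routed, they form a layer. Otherwise the set $S$ satisfies $p/(4D)\le\vol(S)\le p/2\le\vol(X)/2$ and $\delta_X(S)\le3p/C\le\gamma\varphi\vol(S)$. The step then fails and we return $S$. A job is cancelled when its path loses an edge or its sink. Once all jobs are served, we declare that $X$ is an expander.

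\emph{Correctness.} Let $\vol(S)\le\vol(X)/2$ and $z=\delta_X(S)$, and let $S$ hold $a$ sound and $b$ needy units. The witness was built on at least $3M/4$ units, so at least $a/4$ witness edges leave the set of sound units in $S$. None of them is broken, so each crosses the cut or ends at a needy unit in $S$. Each job in $S$ crosses the cut or ends at a unit in $S$. Hence
\[
a/4\le rCz+rb,\qquad Db\le LCz+L(a+b).
\]
These give $a+b\le4rCz+5rb\le4rCz+(Cz+a+b)/2$. Thus $2\vol(S)=a+b\le9rCz$, and $z\ge\varphi\vol(S)$.

\emph{Running time.} An edge lies on $\Ot(1/\varphi)$ paths, and a unit is an end of $\Ot(1)$ paths. A path meeting a returned set $S$ has an end in $S$ or uses one of its at most $\gamma\varphi\vol(S)$ cut edges. So an operation of cost $\omega$ creates $\Ot(\omega)$ needy units and arrivals, including those from a failed step. Steps take $\Ot(1/\varphi)$ time per pending job.

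A build takes $\Ot(M/\varphi)$ time. If it is abandoned, then $M=\Ot(\vol(S))$, which pays for it and, together with later insertions, for the next attempt. Any other build happens only after $\Omega(M/D)$ units have been inserted, deleted or made needy since the previous one.
\end{proof}

\section{Fully Dynamic Expander Hierarchy}

In this section we prove Theorem~\ref{thm:main}. Set $\alpha=1/(28\gamma\ell)$ and $\eta=\ell/\alpha$.

\subsection{The Algorithm}

We keep nested partitions $\cP_0,\dots,\cP_\ell$ of the vertices, where $\cP_0$ consists of singletons. Their parts, called \emph{clusters}, form a forest; clusters at different levels are different objects. Let $G^i$ be the contraction of $G$ by $\cP_i$, with edge set $E^i$. A \emph{port} of a cluster $U$ is an edge leaving $U$, located at its endpoint in $U$.

For $U\in\cP_{i+1}$, let $\vol(U)$ be the total number of ports of its children, and let $|U|$ be its number of vertices of $G$. The cluster has a \emph{rank} $r_U$, initially $0$. Let
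\[
\phi_U=2^{r_U}\phi,\qquad X_U=G^i[U]^{\alpha/\phi_U}.
\]
We run Lemma~\ref{l:cert} on $X_U$ with $\varphi=\phi_U$, and query it whenever $X_U$ has changed.

An update inserts or deletes its edge in the graphs $G^i$ and $X_U$ and leaves the partitions unchanged. We then apply the following moves, giving priority to the first, until none applies. The resulting state is called \emph{stable}.
\begin{description}
\item[Detach.] If a cluster has no ports and has siblings, split it off from its parent into a new parent of the same rank.
\item[Split.] If the structure for $X_U$ returns $S$, replace $U$ by $S$ and $U\setminus S$, both of rank $r_U$. The side $U\setminus S$ keeps the name and data structure of $U$.
\item[Raise.] If $\out(U)>\eta\phi_U\vol(U)$, increase $r_U$ by one and restart the structure for $X_U$.
\item[Merge.] If $|E^{i+1}|>\eta\phi|E^i|$, remove all proper ancestors of the non-isolated vertices of $G^i$. Put these vertices in one new cluster at each higher level.
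\end{description}
A raise requires $\eta\phi_U<1$, so always $\phi_U\le\alpha$ and $r_U\le\ell$. Detaching isolated vertices ensures $|U|\le4m$.

In a stable state, the three properties of a decomposition hold at every level, with slack $1$ and hidden factor $\eta$. Since $|E^{i+1}|\le\eta\phi|E^i|\le|E^i|/2$, we have $E^\ell=\emptyset$ and the stated depth. It remains to bound the work.

\subsection{The Analysis}

Summing over the clusters of positive level, define
\[
\Psi=\sum_U\Big[\big(2-r_U/\ell\big)\out(U)+14\gamma\,\phi_U\vol(X_U)\log_2|U|\Big].
\]
Since $\phi_U\lceil\alpha/\phi_U\rceil\le2\alpha$, a port of $U$ contributes between $1$ and $3$ to the term of $U$. An edge of $X_U$ contributes at most $1$. So an insertion raises $\Psi$ by at most $6\ell$, and a deletion does not raise it. The \emph{tree path} of an edge is the list of clusters on the path between its endpoints.

\begin{lemma}\label{l:moves}
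No move increases $\Psi$. A split, raise or merge that decreases $\Psi$ by $\Delta$ takes $\Ot(\Delta/\phi^2)$ amortized time. It changes $\Ot(\Delta)$ edges of the graphs $G^j$ and the tree paths of $\Ot(\Delta/\phi)$ edges.
\end{lemma}
\begin{proof}
\emph{Split and detach.} Let $U\in\cP_{i+1}$ be divided into $S_1=S$ and $S_2$ by cutting $z$ edges. Shrinking the logarithms releases
\[
\Gamma=14\gamma\phi_U\sum_{j=1,2}\vol_{X_U}(S_j)\log_2\frac{|U|}{|S_j|}\ \ge\ 14\gamma\phi_U\vol_{X_U}(S).
\]
The inequality holds because one side has at most $|U|/2$ vertices and both sides have volume at least $\vol_{X_U}(S)$. Each cut edge becomes two ports and an edge in the parent's graph, which adds at most $7$. Nothing else changes. As $z\le\gamma\phi_U\vol_{X_U}(S)\le\Gamma/14$, we get $\Delta\ge\Gamma/2$. For a detach, $z=0$ and $\Delta=\Gamma\ge0$.

Removing $S$, adding the new self-loops, and starting a structure for $S$ have cost $O(\vol_{X_U}(S))=O(\Gamma/\phi)$ in Lemma~\ref{l:cert}. This also bounds the number of changed tree paths. Among the contracted graphs only $G^{i+1}$ changes, in $\out(S)\le z+\phi_U\vol_{X_U}(S)/\alpha=\Ot(\Gamma)$ edges. Each of these has cost $O(1/\phi)$ in the parent's structure.

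\emph{Raise.} Doubling $\phi_U$ increases $\phi_U\lceil\alpha/\phi_U\rceil$ by at most $\phi_U$. The second part of the term of $U$ therefore grows by at most $14\gamma\ell\phi_U\vol(U)<\out(U)/(2\ell)$. The first part drops by $\out(U)/\ell$. The restart has cost $O(\vol(X_U))=O(\out(U)/\phi)$.

\emph{Merge.} The removed terms total at least $2|E^{i+1}|$. The only nonzero new term is at most $28\gamma\ell\phi|E^i|\le|E^{i+1}|$. So $\Delta\ge|E^{i+1}|\ge\phi|E^i|$. The move has cost $\Ot(|E^i|)$, changes only tree paths of edges in $E^i$, and changes at most $\ell|E^{i+1}|$ edges of contracted graphs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Initially $\Psi=0$, and always $\Psi\ge0$. So during $k$ updates the moves decrease $\Psi$ by at most $6\ell k$ in total, and Lemma~\ref{l:moves} bounds their work. An update itself has cost $O(\ell/\phi)$ in Lemma~\ref{l:cert}. Each deletion or split causes $\Ot(1)$ detaches, and each of these takes $\Ot(1)$ time.
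\end{proof}

\subsection{Forced Cuts}

The same potential pays for cuts that are sparse in $G$ but invisible in the contracted graphs. To \emph{force} an edge set $Z$ in a stable state, delete $Z$, apply only detaches and splits until none applies, and reinsert $Z$. Let $\rho=12\ell/\phi$.

\begin{lemma}\label{l:force}
In a stable state, let $S_1,S_2,\dots$ be disjoint vertex sets. Suppose each lies in a cluster $U\in\cP_{i+1}$ and contains at most $\vol(U)/2$ ports of level-$i$ clusters. Let $y$ be the total number of such ports in the sets, and let $Z$ consist of the edges that leave one of the sets and stay inside its cluster. If $y\ge\rho|Z|$, then forcing $Z$ decreases $\Psi$ by at least $\phi y/2\ge6\ell|Z|$.
\end{lemma}
\begin{proof}
At most one component of $G[U]-Z$ has more than $|U|/2$ vertices. Whether or not it lies in one of the sets, the other components contain at least half as many ports as the sets inside $U$ do. So at least $y/2-2|Z|\ge y/4$ ports survive the deletion and lie in such other components.

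After the splits every cluster is connected. The level-$(i+1)$ cluster around each of these ports has therefore at least halved, and the port has contributed at least $14\gamma\phi$ to the amounts $\Gamma$ above. Thus $\Psi$ has dropped by at least $\phi y$. Reinsertion adds at most $6\ell|Z|\le\phi y/2$.
\end{proof}

Consequently, over $k$ updates, the values $y$ of all forced cuts sum to $O(\ell k/\phi)$, and the sizes $|Z|$ sum to at most $k$. The bounds of Theorem~\ref{thm:main} and Lemma~\ref{l:moves} remain valid.

\section{Controlling Small Cuts}

From now on fix $\phi=1/(2\eta)$. This section proves the following lemma.

\begin{lemma}\label{l:B}
Let $N\le\poly(m)$ be at least a sufficiently large polylogarithm. In amortized time $N^{O(1)}$ we can maintain an unweighted graph $B$ with $\Ot(m)$ edges and $\Ot(1)$ amortized changes per update. Its vertices are \emph{terminals}, which include the vertices of $G$, and \emph{centers}. It has these properties.
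\begin{itemize}
\item[(B1)] No edge joins two terminals.
\item[(B2)] Any two centers in one component are $\lambda$-edge-connected, where $\lambda=N/\polylog$.
\item[(B3)] Identifying certain pairs of terminals turns $B$ into a graph that is $\polylog$-equivalent to $G$. These pairs, viewed as edges between components of $B$, form a forest.
\end{itemize}
\end{lemma}

After an update we stabilize the hierarchy, repair the anchors of Section~\ref{s:anchor}, and recompute the gadgets of Section~\ref{s:gadget}. Whenever one of these tasks forces a cut, we start again from stabilization. We update $B$ once this process ends.

\subsection{Pieces and Torsos}

Every cluster is \emph{light} or \emph{heavy}, and every cluster of positive level is \emph{small} or \emph{big}, subject to the following conditions:
\[
\text{light: }\out\le8N,\qquad\text{heavy: }\out\ge4N,\qquad\text{small: }\vol<4N,\qquad\text{big: }\vol\ge2N.
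\]
Clusters start light and small, and change status only when its condition fails in a stable state. A heavy cluster of positive level is big, and so is the parent of any heavy cluster.

The \emph{record} of an edge is its tree path with all statuses, except whether the topmost cluster is light. When a record changes, we treat the edge and its ports as deleted and inserted anew. There are $\Ot(1)$ amortized record changes per update. Indeed, Lemma~\ref{l:moves} bounds the changes of tree paths. A status change of $U$ affects at most $\out(U)$ or $\vol(U)$ records, respectively, and that quantity has changed by a constant fraction of its current value since the previous such change.

A \emph{piece} is a light cluster or a cluster of level $0$. The \emph{weight} of a piece is its number of ports. For a cluster $U$ of positive level, let $F(U)$ be obtained from $G[U]$ by contracting the maximal pieces strictly below $U$. If $U$ is light, we call $F(U)$ a \emph{torso}. Every edge lies in exactly one torso, and its record determines its endpoints there. If $U'$ is a heavy child of $U$ of positive level, then $F(U')$ is an induced subgraph of $F(U)$.

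We use the following \emph{persistence} property. A connected subgraph of $F(U)$ that contains a child $P$ of $U$ stays a subgraph of $F(U)$ as long as its edges and some port of $P$ keep their records. To see this, consider a cluster other than $P$ on the way from one of its pieces up to $U$, excluding $U$. Some edge of the subgraph leaves this cluster, and the record of that edge includes the cluster's status and parent.

\subsection{Anchors}\label{s:anchor}

We connect every port in a big torso to a large expander. Take $L$ from Lemma~\ref{l:layers} with $f=4\ell$. Every port of a piece with a big parent has $L$ jobs, and one instance of that lemma manages all of them.

\paragraph{A Step.}
Let $p$ jobs be pending. Choose $i$ such that at least $p/\ell$ of them belong to pieces of level $i$. Work in the union of the graphs $F(U)$ over big $U\in\cP_{i+1}$, treating ports that leave $U$ as self-loops. The tokens are the pending jobs of level $i$. Every port with no pending job is a sink of capacity one. Apply Lemma~\ref{l:flow} with $\nu=2p$ and $C=\lceil48\rho\ell L\rceil$.

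If at least half the tokens are routed, they form a layer. A job routed to a port $x$ takes a childless job of $x$ as its \emph{parent}. Such a job exists because $x$ receives at most one child per layer.

Otherwise the set $S$ has weight at most $2p$ and contains at least $p/(2\ell)$ unrouted jobs. Decompose the subgraph induced by $S$ using Fact~\ref{f:sw} with $\epsilon=1/(16\rho\ell L)$. Together with $\delta(S)$, at most $p/(4\rho\ell L)$ edges leave the parts. There are two cases.
\begin{itemize}
\item At least half the unrouted jobs lie in parts of weight at least $N$. These parts become \emph{cores}, each with a new \emph{center}. The unrouted jobs in them become \emph{roots} attached to the center, and form a layer.
\item Otherwise, the parts of weight less than $N$ contain at least $p/(4\ell L)$ ports of level-$i$ clusters. Each lies in one big cluster $U$, and $N\le\vol(U)/2$. So Lemma~\ref{l:force} applies. We force the cut, and the step fails.
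\end{itemize}

\paragraph{Maintenance.}
Cores keep the weights they had when created. They are pruned by Fact~\ref{f:sw}, where every deletion of an original port counts as a hit, and they vanish when their layer is dissolved. A job is cancelled when its path loses an edge, when its parent is cancelled or deleted, or when it is a root whose piece leaves its core.

Parents lie in older layers, so jobs form disjoint chains of length at most $L$, each ending at a root. The \emph{anchor} $a(x)$ of a port $x$ is the center at the end of the chain of its first job. By persistence and induction along the chain, the paths and the core of this chain lie in $F(U)$, where $U$ is the parent of the piece of $x$.

A record change causes $\Ot(1)$ amortized arrivals, and a failed step is paid for by its value $y$. So the time, and the changes to anchors and cores, are $\Ot(1)$ amortized per update.

\begin{lemma}\label{l:anchor}
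There is $\kappa=\polylog$ such that the following holds once all jobs are served. Let $U$ be big, and take a cut of $F(U)$ of value $z$. Place the center of every core in $F(U)$ with the majority of the core's weight. Then
\begin{enumerate}
\item the cores have total weight at most $\kappa z$ on the side opposite to their centers, and at most $\kappa z$ ports in $F(U)$ are separated from their anchors;
\item if $z\le\lambda:=\phi N/(16\kappa)$, then one side has weight at most $\kappa z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every edge lies in at most $L$ cores, so Fact~\ref{f:sw} bounds the opposite weight by $\Ot(z)$. If a port is separated from its anchor, its chain has a path crossing the cut or a root opposite to its center. At most $LCz$ paths cross the cut. There are at most $L$ roots per unit of core weight, and each chain has at most $L$ jobs. This proves the first claim.

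A core of original weight $w\ge N$ still has weight at least $0.9w$, and it has lost at most $0.1w$ ports. A side of current weight at most $N/4$ therefore holds a minority of every core. All its ports are separated from their anchors, so its weight is at most $\kappa z$. It thus suffices to find a side of weight at most $N/4$.

We use induction on the level of $U$. In each heavy child of positive level, move the lighter side across the cut. By induction, this moves weight at most $\kappa z$ in total. We obtain a cut of $X_U$ of value at most $2\kappa\lambda$. One of its sides has volume at most $2\kappa\lambda/\phi=N/8$, so it contains no heavy child. The corresponding side of the original cut has weight at most $N/8+\kappa\lambda\le N/4$.
\end{proof}

\subsection{Gadgets}\label{s:gadget}

Let $\sigma$ be a sufficiently large constant multiple of $\rho\ell$, and let $\lambda_0=\lambda/\sigma$. A light cluster $Y$ is \emph{linked} if every cut of $G[Y]$ of value $z\le\lambda_0$ has a side with at most $\sigma z$ ports of $Y$. Since $Y$ has at most $8N$ ports, \emph{every} cut of a linked cluster, of any value $z$, has a side with at most $\sigma'z$ ports. Here $\sigma'=4N/\lambda_0=\polylog$.

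Consider a graph carrying the ports of $Y$. For a set $A$ of ports, let $c_A(S)$ be $\delta(S)$, plus the number of ports of $A$ outside $S$, plus the number of other ports inside $S$. Let $f(A)=\min_Sc_A(S)$. A \emph{gadget} for $Y$ is obtained from $G[Y]$ by identifying vertices. It must preserve $f(A)$ whenever $f(A)\le\lambda_0$, and have at most $g=O(N^3)$ edges and ports. A cluster of level $0$ is its own gadget.

\begin{lemma}\label{l:gadget}
Suppose all jobs are served, and all light clusters below a light cluster $Y$ are linked and have gadgets. In $N^{O(1)}$ time we can compute a gadget for $Y$, and either certify that $Y$ is linked or find a cut to which Lemma~\ref{l:force} applies.
\end{lemma}
\begin{proof}
We may assume that $Y$ has ports. Let $J$ be $F(Y)$ with every light piece replaced by its gadget. Degrees in $J$ include the ports of $Y$. The records let us explore $J$ locally without building it.

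\emph{The graph $J$ preserves the values $f(A)\le\lambda_0$.} Take an optimal set $S$ in $G[Y]$. In every light piece, replace $S$ by the gadget's optimum for the set of ports located in $S$. That optimum costs at most the number of edges that $S$ cut inside the piece, and its cost already counts every port that changes side.

\emph{Every cut of $J$ of value at most $\lambda_0$ has a side of volume at most $q=8Ng$.} If $Y$ is small, all of $J$ has volume at most $q$. Otherwise, place every piece with the majority of its ports. As light pieces are linked, this gives a cut of $F(Y)$ of value at most $\sigma\lambda_0=\lambda$. By Lemma~\ref{l:anchor}, one side has weight at most $N$. The corresponding side in $J$ lies in at most $N$ gadgets on that side and at most $\lambda_0$ gadgets that are cut, because gadgets are connected.

\emph{Localization.} Let $R$ minimize
\[
(q+1)\big(\delta_J(R)+\#\{\text{ports of $Y$ outside }R\}\big)+\vol_J(R).
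\]
This is the minimum cut of a flow problem with supply $q+1$ at each port, edge capacities $q+1$, and sink capacities equal to degrees. The total supply is at most $8N(q+1)$. So augmenting paths find $R$ in $N^{O(1)}$ time, and $\vol_J(R)\le8N(q+1)$.

Let $S$ be optimal for $A$, with $c_A(S)\le\lambda_0$. Complementing both if necessary, assume $\vol_J(S)\le q$. Let $x$ be the number of ports in $S\setminus R$. Comparing $R$ with $S\cup R$ and using integrality gives $\delta_J(S\cup R)\ge\delta_J(R)+x$. By submodularity, $\delta_J(S\cap R)\le\delta_J(S)-x$. Hence $c_A(S\cap R)\le c_A(S)$, and we may identify all vertices outside $R$.

\emph{Compression.} The resulting graph has $N^{O(1)}$ edges. Regard the ports as pendant edges, and apply Fact~\ref{f:kw} to the line graph with $X$ the set of ports. Contract all non-port edges outside the returned set. This preserves every $f(A)$ and yields the gadget.

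\emph{The test.} Run the sparsest cut approximation on the gadget, with ports as weights. If it finds a cut of value $z$ with at least $\rho z$ ports on each side, then this is a cut of $G[Y]$ whose edges we know. Lemma~\ref{l:force} applies to one of its sides.

Suppose $Y$ is not linked, as witnessed by a cut of value $z\le\lambda_0$. Let $A$ be the ports on one side, so that $f(A)\le z$. The gadget then has a cut of value at most $z$ with more than $(\sigma-1)z$ ports on each side. By the choice of $\sigma$, the test finds a cut.
\end{proof}

Gadgets and linkedness depend only on $G[Y]$ and the ports of $Y$. Working upwards by level, we apply the lemma to every light cluster for which these have changed or which has just become light. There are $\Ot(1)$ such clusters per update, amortized. When the process ends, all light clusters are linked.

\subsection{The Graph \boldmath$B$}

\begin{proof}[Proof of Lemma~\ref{l:B}]
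Give every small cluster a center, and let it be the anchor of all ports of the cluster's children. The centers of $B$ are these and the centers of cores. Each piece $P$ has a terminal $P^-$, which is the vertex itself at level $0$. Each light cluster $Y$ of positive level has a second terminal $Y^+$. The edges are:
\begin{enumerate}
\item $(P^-,a(x))$ for every port $x$ of a piece $P$;
\item $(a(x),a(x'))$ for every torso edge, where $x$ and $x'$ are its two ports in the torso;
\item $(Y^+,a(x))$ for every port of $Y$, where $x$ is the corresponding port of a piece in $F(Y)$;
\item for every core and every surviving original port of one of its pieces $P$, an edge from its center to $P^-$.
\end{enumerate}
The bounds on size and changes follow from Section~\ref{s:anchor}, and (B1) is clear. Each component of $B$ belongs to one torso. We identify $Y^+$ with $Y^-$, and these pairs form a forest because torsos are nested.

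For (B2), take a cut that separates two centers of a torso, which must be big. Each of the two has at least $0.9N$ edges of type~4. If fewer than $N/2$ edges are cut, both sides contain pieces of total weight at least $0.4N$. By Lemma~\ref{l:anchor}, more than $\lambda$ torso edges are then cut. Torso edges correspond to edge-disjoint paths in $B$, of types $1,2,1$, so the cut has value more than $\lambda$.

For (B3), every edge of $G$ corresponds to a walk in the identified graph. It climbs from each endpoint through the light clusters that the edge leaves, using types 1 and 3, and closes with type~2. These walks are edge-disjoint, which gives the lower bound.

Conversely, fix a cut $S$ of $G$. Place every light cluster with the majority of its ports, and call the remaining ports \emph{errors}. By linkedness there are at most $\ell\sigma'\delta_G(S)$ errors. A cut torso edge crosses $S$ or has an error as a port, so the torso cuts have total value $z=\Ot(\delta_G(S))$.

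Place every center with the majority of the weight of its core or small torso. By Lemma~\ref{l:anchor} and the expansion of $X_Y$ for small $Y$, only $\Ot(z)$ edges of types 1 and 4 are cut. A cut edge of type~2 comes from a cut torso edge or a cut edge of type~1. A cut edge of type~3 comes from an error or a cut edge of type~1.
\end{proof}

\section{Increasing the Capacities}

We next replace $B$ by a graph that changes rarely. Fix polylogarithmic numbers $\beta$, $\theta$ and $N_0$, each sufficiently large in terms of the earlier ones. The $\Ot(\cdot)$ bounds on cut values and numbers of changes below depend on none of them, so this choice is not circular.

A \emph{$\mu$-reduction} of a dynamic graph $G$ is a dynamic graph $H$ with two kinds of edges. It contains an unweighted graph $G'$, whose edges are given capacity $\mu$, and \emph{links} with integer capacities. We require:
\begin{itemize}
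\item[(R1)] $H$ is $\beta$-equivalent to $G$.
\item[(R2)] Every link is a bridge of $H$.
\item[(R3)] $G'$ has at most $m$ edges. After $k$ updates to $G$, it has undergone at most $\beta k/\mu$ updates, and the link capacities have total variation at most $\beta k$. Moving a link counts as lowering its capacity to zero and creating a new one.
\end{itemize}

\begin{theorem}\label{thm:red}
There is a constant $a\ge1$ such that the following holds for $N_0\le N\le\poly(m)$ and $\mu=\lfloor\sqrt N\rfloor$. Suppose a subroutine maintains a $\mu'$-reduction of any dynamic graph with at most $m$ edges, for some $\mu'\ge\theta$. Then we can maintain a $\mu$-reduction of $G$ in amortized time $N^a$, plus the time for running the subroutine on $G'$. If $N\ge m^4$, then $G'$ has no edges and no subroutine is needed.
\end{theorem}

Let $B$ be given by Lemma~\ref{l:B}, and let $H'$ be the subroutine's reduction of $G'$.

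\subsection{The Algorithm}

\paragraph{Cube Edges.}
Number the $d$ edges of each terminal by $0,\dots,d-1$; after a deletion, the last edge takes the free number. Join the centers at the ends of two such edges whenever their numbers differ in one bit.

Suppose a cut has $s$ of the $d$ neighbors, counted with multiplicity, on the less popular side. Then between $s/2$ and $O(\ell s)$ of these \emph{cube edges} are cut. The lower bound holds because the first $2^{\lfloor\log_2d\rfloor}$ numbers form a hypercube, of edge expansion $1$, and the others are matched into it. We add the cube edges to $B$. This multiplies cut values and the number of changes by $O(\ell)$.

\paragraph{Rings.}
The edges of $H'$ of capacity $\mu'$ that are not links are \emph{strong}. A link becomes strong when its capacity reaches $2\theta$, and stays strong until the capacity falls below $\theta$. Maintain a minimum spanning forest of the union of the strong edges, with weight $0$, and $B$, with weight $1$. Ties favor older edges. These two graphs share only centers.

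For each tree, join its centers into a cycle in Euler tour order. These cycles are the \emph{rings}, and $\cR$ denotes their union. All centers of a component of $B$ lie on one ring. Adding or removing a forest edge changes $O(1)$ ring edges, and none unless both sides contain centers. Routing the ring edges in the forest uses each forest edge at most twice.

\paragraph{Bundles.}
The edges of $B$ are the jobs of an instance of Lemma~\ref{l:layers} with $f=2$ and at most $L$ layers. A step lists the center ends of the pending edges in ring order. It divides the list of each ring into consecutive \emph{groups} of at least $\mu$ and fewer than $2\mu$ ends. A ring with fewer than $\mu$ ends gives a single group. Each group spans an \emph{interval} of its ring, and the first center of the interval is its \emph{representative}. The intervals of one step are edge-disjoint.

The pending edges now form a graph on groups and terminals. Decompose it by Fact~\ref{f:sw} with $\epsilon=1/4$, using numbers of ends as weights. The parts are the \emph{bundles}. The edges inside them, at least half of all pending edges, are served.

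A bundle with one group has that group's representative as its \emph{hub}. A bundle with several groups gets a new vertex as its hub, joined by a \emph{spoke} to the representative of each group. All such groups have weight at least $\mu$, because a bundle lies on one ring. The graph $G'$ consists of the rings and the spokes.

Bundles are pruned by Fact~\ref{f:sw}. A pruned group loses its spoke, edges at pruned vertices or in discarded bundles are cancelled, and a bundle without edges is dropped. When a ring edge disappears, we cancel and delete from its bundle every edge of the at most $L$ groups whose intervals contain it. These groups then vanish. Euler tour trees, with the interval ends marked, support all of this in $\Ot(1)$ time per operation.

\paragraph{Processing an Update.}
Apply the changes of $B$ to the forest, deletions first. Then repeat the following until step~3 leaves the rings unchanged.
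\begin{enumerate}
\item Process all cancellations and serve all pending edges.
\item Pass the changes of $G'$ to the subroutine.
\item Apply the changes of strong edges to the forest and the rings.
\end{enumerate}
At the end, a terminal of degree $d$ has a bundle holding at least $d/L$ of its edges, since it lies in at most one bundle per layer. We choose this as its \emph{main bundle}, and keep it while it holds at least $d/(2L)$ of the terminal's edges. The terminal gets a link of capacity $d$ to the hub of its main bundle. Let $H_0$ consist of these links and $G'$, with capacity $\mu$ on its edges. We obtain $H$ from $H_0$ by the identifications of (B3).

\subsection{The Analysis}

Every center end of a served edge can reach its hub along its interval and spoke. We call these the \emph{hub paths}. They have congestion at most $2\mu L$ in $G'$.

\begin{lemma}\label{l:strong}
After step~3, any two centers in one component of $B$ are connected by strong edges. Consequently, the forest path between any two centers of a tree consists of strong edges.
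\end{lemma}
\begin{proof}
Take a cut of the graph $G'$ passed in step~2 that separates two centers of one component. Place every terminal with the majority of its neighbors. By (B2), at least $\lambda$ edges of $B$ are cut. By the cube inequality, at least $\lambda/3$ of them join two centers. The hub paths show that the cut of $G'$ has value at least $\lambda/(6\mu L)$, which is at least $2\beta\theta$ as $N\ge N_0$.

By (R1) for the subroutine, the two centers have connectivity at least $2\theta$ in $H'$. By (R2), every link on a path between them separates them, so it is strong.

For the second claim, a maximal subpath of edges of $B$ would join two centers of one component. They are connected by edges of weight $0$, which contradicts minimality.
\end{proof}

\begin{lemma}\label{l:equiv}
When the loop ends, for every placement of the terminals the minimum cuts in $B$ and $H_0$ are within a polylogarithmic factor of each other.
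\end{lemma}
\begin{proof}
First fix a placement of all vertices of $H_0$. The hub paths and links show that $O(L\delta_{H_0})$ cut edges of $B$ either join two centers or lie in the main bundle of their terminal. Consider a terminal of degree $d$ whose less popular side has $s$ neighbors. If it is placed on the popular side, $s$ of its edges are cut. Otherwise at most $d\le2L(s+x)$ are cut, where $x$ counts its cut edges in the main bundle. Since $s$ is at most twice its number of cut cube edges, $\delta_B=\Ot(\delta_{H_0})$.

Now fix a placement of the vertices of $B$. Place each group with its representative, and each new hub with the majority of the weight of its bundle. At most $z=\delta_B+2\mu L\delta_\cR$ edges are cut inside bundles. So bundles with several groups have total weight $\Ot(z)$ opposite to their hubs.

A cut spoke accounts for weight at least $\mu$. A cut link of capacity $d$ accounts for weight at least $d/(2L)$ or, if the bundle has one group, for that many cut edges. Therefore
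\[
\delta_{H_0}\le\beta_1(\delta_B+\mu\delta_\cR),\qquad\beta_1=\polylog.
\]
By Lemma~\ref{l:strong}, the rings can be routed on strong edges, using each at most twice. Strong edges have capacity at least $\theta$, so (R1) for the subroutine gives $\theta\delta_\cR\le2\beta\delta_{G'}$. Hence $\beta_1\mu\delta_\cR\le(2\beta\beta_1/\theta)\,\delta_{H_0}\le\delta_{H_0}/2$ by the choice of $\theta$. It follows that $\delta_{H_0}\le2\beta_1\delta_B$.
\end{proof}

The second half of the proof applies to any placement of $B$, and in particular to cuts of value zero. So when the loop ends, $H_0$ does not connect different components of $B$.

\begin{lemma}\label{l:rate}
The loop terminates. After $k_B$ edge changes of $B$, there have been at most $k_B/\mu$ changes of ring edges, $\Ot(k_B/\mu)$ updates of $G'$, and $\Ot(k_B)$ arrivals.
\end{lemma}
\begin{proof}
We first show that applying $b$ changes of $B$ to the forest changes $O(b/\lambda)$ ring edges. By Lemma~\ref{l:strong}, deleting edges of $B$ changes no ring. Removing a center matters only if it shared a ring with another center. In that case the two were in one component, so it had degree at least $\lambda$.

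Insertions can only join trees. Call a set \emph{old} if it is a component of the previous graph $B$ or a single new center. The centers of an old set lie in one tree. Suppose an insertion joins two trees that both contain centers. Then each tree contains a center that is now connected in $B$ to a center of another old set. By (B2), the old set of such a center is left by at least $\lambda$ edges, all of them new. There are at most $2b/\lambda$ such old sets, and so at most that many such insertions.

Now let $c$ be the total number of ring changes at the end of some execution of step~3. Let $k'$ be the number of updates of $G'$ so far. Each change of $B$ causes $\Ot(1)$ amortized arrivals, and each ring change causes $\Ot(\mu)$. A step on $p$ edges creates at most $2p/\mu$ spokes. By Lemma~\ref{l:layers},
\[
k'\le\beta_2(k_B/\mu+c),\qquad\beta_2=\polylog.
\]
By (R3) for the subroutine, strong edges have changed at most $\beta k'/\mu'+\beta k'/\theta\le2\beta k'/\theta$ times. Thus
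\[
c\le O(k_B/\lambda)+O(\beta\beta_2/\theta)\,(k_B/\mu+c).
\]
By the choice of $\theta$ and $N_0$, this gives $c\le k_B/\mu$, and the other bounds follow. Every iteration except the last increases $c$, so the loop terminates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Lemma~\ref{l:equiv} and (B3) give (R1). Every terminal is a leaf of $H_0$, and $H_0$ does not connect different components of $B$. So the forest property in (B3) gives (R2).

For (R3), we have $k_B=\Ot(k)$, and Lemma~\ref{l:rate} bounds the updates of $G'$. A terminal changes its main bundle only after a number of its edges proportional to $d/L$ have been inserted, deleted or made pending. The link capacities therefore have variation $\Ot(k_B)$.

There are $\Ot(m/\mu)$ spokes. A center shares a ring with another only if it has degree at least $\lambda$ before or after the current update. So $G'$ has at most $m$ edges throughout. All work in this section is $\Ot(1)$ amortized per update, in addition to the time $N^{O(1)}$ of Lemma~\ref{l:B}.

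If $N\ge m^4$, all clusters are small, so every component of $B$ has at most one center. Also, $B$ has fewer than $\mu$ edge ends. So there are no ring edges and no spokes.
\end{proof}

\section{Applications}

\subsection{Dynamic Tree Flow Sparsifier}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Start from $N_0$, and let $N_{j+1}=\lfloor N_j^{1+1/(3a)}\rfloor$ and $\mu_j=\lfloor\sqrt{N_j}\rfloor$. The first index $J$ with $N_J\ge m^4$ is $O(\log\log m)$. Apply Theorem~\ref{thm:red} for $j=J,J-1,\dots,0$, using each algorithm as the subroutine of the next. This yields graphs $G_0=G,G_1,\dots,G_{J+1}$, where $G_{j+1}$ is the unweighted part of a $\mu_j$-reduction of $G_j$ and $G_{J+1}$ has no edges.

Let $k_j$ be the number of updates of $G_j$. Then $k_{j+1}\le\beta k_j/\mu_j\le k_jN_j^{-1/3}$, so
\[
k_{j+1}N_{j+1}^a\le k_jN_j^a.
\]
The total time is therefore at most $(J+1)N_0^ak_0=\Ot(k_0)$.

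Let $T_{J+1}$ have no edges. Let $T_j$ be the union of the links of the $j$th reduction with $T_{j+1}$, scaled by $\mu_j$. By induction and (R1), $T_j$ is $\beta^{J+1-j}$-equivalent to $G_j$. In particular it connects the same vertices as $G_j$, and by induction and (R2) it is a forest. The forest $T_0$ is just the union of all links, each scaled by a fixed factor, so it is maintained explicitly.

Let $Q=\beta^{J+1}$, and let $T$ be $T_0$ scaled by $Q$. Then $\delta_G(S)\le\mc_T(S)\le Q^2\delta_G(S)$ for all $S$. A demand routable in $G$ satisfies the cut condition for every edge of $T$, so it is routable in $T$. A demand routable in $T$ sends at most $Q^2\delta_G(S)$ across each cut $S$. By the flow-cut gap, it is routable in $G$ with congestion $O(Q^2\log n)=(\log n)^{O(\log\log n)}$.
\end{proof}

\subsection{Dynamic Vertex Flow Sparsifiers}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
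Store $T$ in Euler tour trees and link-cut trees~\cite{ST83}. Given $C$, sort it in tour order and add the lowest common ancestors of consecutive vertices. These $O(|C|)$ vertices cut the subforest spanned by $C$ into $O(|C|)$ paths. Replace each path by one edge whose capacity is the minimum on the path. Every demand on $C$ has the same congestion in the result as in $T$.
\end{proof}

\end{document}
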